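\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\spec}{\operatorname{sp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bs}{{\mathbf s}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title[Radiation damping of a trapped soliton]
{Radiation damping of a soliton trapped by a weak delta impurity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

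\begin{abstract}
A soliton of the cubic nonlinear Schr\"odinger equation placed near a weak attractive delta impurity oscillates like a classical particle. We prove that it cannot keep doing so. Whatever the initial amplitude of the oscillation, the amplitude which survives as $t\to\infty$ tends to zero with the strength of the impurity. The data are only assumed to lie in $H^1$ and to have energy below the escape level. No symmetry, spatial decay or Fermi golden rule is assumed. We show that long time limits of solutions are reflectionless on both half-lines, and that a reflectionless oscillation is incompatible with the complex singularities of the classical orbit.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the long time behaviour of solutions of
\begin{equation}\label{nls0}
i\partial_tu+\tfrac12\partial_x^2u+q\delta_0(x)u+|u|^2u=0,\qquad 0<q\ll1 .
\end{equation}
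The flow is globally defined on $H^1(\RR)$. It conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
H_q(u)=\frac14\int(|\partial_xu|^2-|u|^4)\,dx-\frac q2|u(0)|^2 .
\]
By scaling we fix the mass to be $2$. The ground state is then $v_{1+q}$, where $v_\lambda(x)=\lambda\sech(\lambda|x|+\tanh^{-1}(q/\lambda))$. A soliton at rest infinitely far from the impurity has energy $H_0(\sech)=-1/6$. Below that level the soliton is trapped, and we show that it ends up near the bottom of the well.

\begin{theorem}\label{T1}
For all $\gamma,\rho>0$ there is $q_0>0$ with the following property. If $0<q<q_0$ and $u$ is an $H^1$ solution of \eqref{nls0} with
\begin{equation}\label{hyp}
\|u\|_{L^2}^2=2,\qquad H_q(u)\le-\tfrac16-\gamma q,
\end{equation}
then
\[
\limsup_{t\to\infty}\ \inf_{\theta\in\RR}\|u(t)-e^{i\theta}v_{1+q}\|_{H^1}\le\rho .
\]
In particular, let $u_q(x,0)=e^{i\sqrt q\,v_0x}\sech(x-a_0)$, where $a_0\in\RR$ is arbitrary and $|v_0|<\sech a_0$. Then
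\begin{equation}\label{double}
\lim_{q\to0+}\ \limsup_{t\to\infty}\ \inf_{\theta\in\RR}\|u_q(t)-e^{i\theta}\sech\|_{H^1}=0 .
\end{equation}
\end{theorem}

Holmer and Zworski \cite{HZ1} proved that, up to times $cq^{-1/2}\log(1/q)$, the centre of $u_q$ follows the Hamiltonian flow of $\frac12v^2-\frac12q\sech^2a$. The data in \eqref{double} cover all the periodic orbits of that flow. Thus each of these oscillations is seen for a long time, and each is eventually destroyed. It also follows that no breather stays near such an orbit.

The theorem has two limitations. It gives no rate, since the proof uses compactness. It also does not assert that the residual oscillation is exactly zero for a fixed $q$, and we leave that question open.

\subsection{Motivation}
In \cite{HZ2} Holmer and Zworski report numerical experiments in which a soliton oscillates about the impurity and ``breathes''. They connect the breathing with loss of speed and of mass. As a first step they analyse even data near the ground state for $t\ll q^{-1/2}$. For even data the equation is integrable, and Deift--Park \cite{DP} went on to obtain asymptotics for all times. An even soliton cannot move, however, so these results say nothing about the slowing down.

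The known relaxation theorems for trapped solitons without this symmetry are local. Cuccagna--Maeda \cite{CM} treat small solutions with a delta potential. Masaki--Murphy--Segata \cite{MMS} treat small perturbations of solitary waves for higher powers, when there are no internal modes. Gang--Sigal \cite{GS} prove relaxation of small oscillations in a slowly varying well. They assume a Fermi golden rule of high order and, on the line, a nonlinearity which is very flat at zero. They list as an open problem the link between such results and the finite time particle dynamics of \cite{FGJS}. For recent work on the line without a potential see Martel \cite{Ma} and Li \cite{Li}.

For oscillations which are not small, the closest result that we know points the other way. Bambusi--Maspero \cite{BM} show, for smooth potentials of size $q$ in three dimensions, that the mechanical energy of the soliton is frozen up to times $q^{-n}$ for every $n$. Theorem \ref{T1} tells what finally happens to such oscillations in the model \eqref{nls0}.

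\subsection{The origin of the damping}
This subsection is heuristic. The soliton oscillates with frequency of order $\sqrt q$, while radiation starts at frequencies of order one. Only harmonics of order $q^{-1/2}$ can radiate. Their size is exponentially small and is governed by the complex singularities of the orbit $a(t)$. Since $\sinh a(t)$ is a harmonic oscillation, these singularities are the times at which $\cosh a(t)=0$, that is, at which a pole of $\sech(x-a)$ hits the impurity.

Near such a time the impurity exerts a force proportional to $k^{-3}$, where $k=1/u(0,t)$. If nothing is radiated, both $k^{-3}$ and $k$ should have bounded frequency support there. But an entire function of exponential type without zeros is an exponential, whereas $k$ behaves like a square root.

The main obstacle to making this rigorous is the threshold resonance of the cubic soliton. Very long waves may linger near the impurity, and they grow exponentially in complex time. We show that such waves would themselves generate radiation.

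\subsection{Method of proof and organization of the paper}
The equation is integrable on each side of the impurity, and we work with the Weyl functions of the two half-lines, introduced in \S\ref{pre}. In \S\ref{lim} we prove that for every long time limit of every $H^1$ solution they continue through the continuous spectrum. In \S\ref{real} we specialize to solutions near a soliton and pass to variables which remain regular at its pole. In \S\ref{cx} we continue the Weyl functions to complex times of size $q^{-1/2}$. In \S\ref{asy} we show that nothing stops this continuation before the singularity, and that it cannot reach the singularity either. The algebra is collected in Appendix \ref{alg}.

Several ideas are borrowed. The study of limit solutions through their time spectrum follows Komech \cite{Ko}. Theorem \ref{T2} is in the spirit of Remling's theorem \cite{Re} and of its version for the KdV flow \cite{Kot}, though the proof is different. Complex singularities were used to rule out breathers by Segur--Kruskal \cite{SK}, and rigorously by Gomide--Guardia--Seara--Zeng \cite{GGSZ}. Our solutions are not known to be periodic. The change of variables in \S\ref{toda} is the classical Toda shift \cite{LSY}, and the factor $\kappa+q$ in \S\ref{diff} comes from Sklyanin's reflection matrix \cite{Sk}.

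\section{Preliminaries}\label{pre}

We rescale time by a factor of two, so that the equation reads
\begin{equation}\label{nls}
i\partial_tu+\partial_x^2u+2q\delta_0u+2|u|^2u=0 .
\end{equation}
The spectral parameter is denoted by $\kappa$, and
\[
h=\sqrt q,\qquad D=-i\partial_t,\qquad \nu=1-\kappa^2,\qquad \Sigma=\CC\setminus(-\infty,0].
\]

\subsection{Trapping and limit solutions}
By \cite{CL} and \cite{We}, for functions of mass $2$ we have $H_0+1/6\ge c\min(1,r^2)$, where $r$ is the $H^1$ distance to $\{e^{i\theta}\sech(\cdot-X)\}$. Under \eqref{hyp} the $H^1$ norm is bounded by an absolute constant, and $H_0(u(t))+1/6\le q(|u(0,t)|^2/2-\gamma)$. Hence, for small $q$ and all $t$, there are $\theta(t)$ and $X(t)$ such that
\begin{equation}\label{trap}
\|u(t)-e^{i\theta(t)}\sech(\cdot-X(t))\|_{H^1}\le Ch,\qquad |X(t)|\le C_\gamma .
\end{equation}

For $x>0$ let $u_\pm(x,t)=u(\pm x,t)$. In formulas at $x=0$ we write $u$ for $u(0,t)$, and
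\[
u'_\pm=\partial_xu_\pm(0+,t)=-qu\pm p .
\]
Here $p$ is the derivative at $0$ of the odd part of the solution. That part solves the free Schr\"odinger equation with a source in $L^\infty H^1$. By Kato smoothing, $\|p\|_{L^2(s,s+1)}\le C$ for all $s$, and $p\in L^2_{\rm loc}$ depends continuously on the data. The identities below therefore extend from data in the domain of the operator to $H^1$ data.

We call $u$ a \emph{limit solution} of a solution $U$ if, for some $t_n\to\infty$, we have $U(t_n+t)\rightharpoonup u(t)$ in $H^1$ for all $t\in\RR$. Every sequence $t_n\to\infty$ has such a subsequence. The convergence is locally uniform in $(x,t)$, the functions $p$ converge weakly in $L^2_{\rm loc}$, and $u$ solves \eqref{nls}. Property \eqref{trap} passes to limit solutions.

\subsection{The Lax pair on the half-lines}
We drop the sign $\pm$. For $\Re\kappa>0$ the Jost vector of \cite{ZS} is the solution of
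\[
\partial_x\psi_1=\kappa\psi_1-u\psi_2,\qquad \partial_x\psi_2=\bar u\psi_1,\qquad \psi\to(0,1)\ \text{ as }x\to\infty .
\]
It is given by a Volterra equation and is holomorphic in $\kappa$. Up to a factor it is the only bounded solution. Since $\partial_x|\psi|^2\ge0$,
\begin{equation}\label{jost}
|\psi|\le1,\qquad |\psi_1|\le\|u\|_{L^\infty}/\Re\kappa,\qquad |\psi_2-1|\le\|u\|_{L^2}^2/\Re\kappa .
\end{equation}
At $x=0$, where we evaluate it from now on,
\begin{equation}\label{lax}
D\psi=\begin{bmatrix}\kappa^2+|u|^2&-\kappa u-u'\\ \kappa\bar u-\bar u'&-|u|^2\end{bmatrix}\psi .
\end{equation}
Let $T(\kappa;t,s)$ be the propagator of \eqref{lax}. It is entire in $\kappa$, and
\begin{equation}\label{sym}
\det T(\kappa;t,s)=e^{i\kappa^2(t-s)},\qquad T(-\bar\kappa;t,s)^*=T(\kappa;s,t).
\end{equation}
In particular it is unitary for $\kappa\in i\RR$. The Weyl function $m=\psi_1/\psi_2$ solves
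\begin{equation}\label{ric}
Dm=\kappa^2m-\kappa u-u'+2|u|^2m-(\kappa\bar u-\bar u')m^2 .
\end{equation}
If $m$ solves \eqref{ric}, then so does $-1/m^*(-\kappa)$, where $m^*(\kappa)=\overline{m(\bar\kappa)}$.

\subsection{A lemma on subharmonic functions}
The following elementary case of Levinson's theorem will be used repeatedly.

\begin{lemma}\label{lev}
Let $w\ge0$ be subharmonic in a disc of radius $r$ centred at $\zeta_0$. If $w\le B\operatorname{dist}(\cdot,L)^{-n}$ for a line $L$, then $w(\zeta_0)\le C_nBr^{-n}$.
\end{lemma}

\begin{proof}
We may assume that $r=B=1$, that $n\ge1$, and (shrinking the disc slightly) that $w$ is bounded. Let $\delta(\zeta)$ be the distance to the boundary, and let $\zeta$ maximize $\delta^{4n}w$. On the disc of radius $\delta(\zeta)/2$ about $\zeta$ we have $w\le Cw(\zeta)$. The mean value inequality on that disc gives $\delta(\zeta)^2w(\zeta)^{1/2n}\le C\int w^{1/2n}\le C$.
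\end{proof}

\subsection{Two sectorial operators}\label{sect}
Let
\[
\Omega_R=\{|\kappa|\ge R,\ |\arg\kappa|\le7\pi/8\}\quad(R\ge2),\qquad \Omega'=\{\Re\kappa\ge1/2\}.
\]
For $\Omega$ one of these sets, $\cX(\Omega)$ is the space of continuous functions, holomorphic inside, with finite norm $\sup|\kappa Y|$. We say that $Y\in\cX(\Omega)$ belongs to $\cD(\Omega)$ if
\[
\cA Y:=\kappa^2Y-\kappa y-y'\in\cX(\Omega)
\]
for some numbers $y,y'$, called the \emph{traces} of $Y$. We give $\cD$ the graph norm. By $\cA_q$ we denote $\cA$ acting on pairs $(Y_+,Y_-)$ with $y_+=y_-$ and $y_+'+y_-'=2qy_+$.

The equation $(\lambda-\cA)Y=G$ means that $Y=(G-\kappa y-y')/(\lambda-\kappa^2)$, with the numerator vanishing at those square roots of $\lambda$ which lie in $\Omega$. For $|q|\le1$ in (ii), and $q\ge0$ in (iii), this determines the traces in each of the following cases:
\begin{enumerate}
\item[(i)] $\cA$ on $\Omega_R$, with $|\lambda|\ge2R^2$ and $|\arg(-\lambda)|\le2\pi/3$ (two roots);
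\item[(ii)] $\cA_{q}$ on $\Omega_R$, with $|\lambda|\ge2R^2$ and $|\arg\lambda|\le\pi/8$ (one root);
\item[(iii)] $\cA_q$ on $\Omega'$, with $|\arg(\lambda-3/10)|\le\pi/2+1/10$ (one root).
\end{enumerate}
In each case $|\lambda-\kappa^2|\ge c(|\lambda|+|\kappa|^2)$ on $\partial\Omega$, so the maximum principle gives
\begin{equation}\label{res}
|\lambda|\,\|Y\|_\cX+|\lambda|\,|y|+|\lambda|^{1/2}|y'|\le C\|G\|_\cX .
\end{equation}
Thus $-\cA$ is sectorial on $\cX(\Omega_2)$ and on $\cD(\Omega_2)$, and $\cA_q$ is sectorial on $\cX(\Omega')^2$. We use the standard theory of such operators \cite[Chapter 2]{Lu}, which does not require dense domains. Define the interpolation spaces
\[
\cN=(\cD(\Omega_2),\operatorname{Dom}\cA^2)_{3/4,\infty},\qquad
\cM=(\cX(\Omega')^2,\operatorname{Dom}\cA_q)_{3/4,\infty}.
\]
By \eqref{res}, the traces of $Y$ are bounded by $C\|Y\|_\cM$, and those of $\cA Y$ by $C\|Y\|_\cN$. The semigroup $e^{-s\cA}$ is locally bounded on $\cN$, and
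\begin{gather}
\|e^{-\cA}\|_{\cX\to\cN}\le C,\qquad \|e^{-s\cA}\|_{\cD\to\cN}\le Cs^{-3/4}\quad(0<s\le1),\label{sgN}\\
\|e^{s(\cA_q-1)}\|_{\cM\to\cM}+s^{3/4}\|e^{s(\cA_q-1)}\|_{\cX\to\cM}\le Ce^{-2s/3}\quad(s>0).\label{sgM}
\end{gather}

\section{Limit solutions do not radiate}\label{lim}

In this section $|q|\le1$ and $U$ is any $H^1$ solution of \eqref{nls}. Constants depend only on $\sup_t\|U(t)\|_{H^1}$. The statements hold on each half-line.

\begin{theorem}\label{T2}
Let $u$ be a limit solution of $U$, with propagator $T$. There are rank one projections $\Pi(\kappa,t)$, holomorphic in $\kappa\in\CC\setminus\RR$, such that $\Pi(t)T(t,s)=T(t,s)\Pi(s)$ and
\begin{equation}\label{dich}
\log\|T(\kappa;t,s)\Pi(\kappa,s)\|\le C(\la\kappa\ra+|\Im\kappa|^{-1})^C,\qquad t,s\in\RR .
\end{equation}
For $\Re\kappa>0$ the range of $\Pi$ is spanned by the Jost vector of $u$. In particular, $m$ continues to $\Sigma$ as a meromorphic solution of \eqref{ric}.
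\end{theorem}

\begin{proof}
Let $\psi$ and $T_U$ refer to $U$. Take $\kappa$ in the open first quadrant, so that $\beta=\Im\kappa^2>0$, and let $t\ge s$. In orthonormal bases whose first vector is $\psi/|\psi|$, the matrix $T_U(t,s)$ is triangular. Its diagonal entries have moduli $|\psi(t)|/|\psi(s)|$ and $e^{-\beta(t-s)}|\psi(s)|/|\psi(t)|$. Put $s_j=\min(s+j,t)$ and $w_j=-\log(|\psi(s_j)||\psi(s_{j+1})|)\ge0$. Multiplying the matrices $T_U(s_{j+1},s_j)$ gives
\[
\|T_U(t,s)\|\le e^{C\la\kappa\ra^2}\sum_{j\ge0}e^{w_j-\beta j}.
\]
Since $w-\beta j/2\le4w^3/(\beta j)^2$ for $w\ge0$, it follows that
\[
\log^+\|T_U(t,s)\|\le C\la\kappa\ra^2+\log(1+2/\beta)+w_0+4\sum_{j\ge1}\frac{w_j^3}{(\beta j)^2}.
\]
We have $-\log|\psi|\le-\log|\psi_2|$. By \eqref{jost}, the right side is a nonnegative superharmonic function in $\Re\kappa>0$ which is at most $1$ at a fixed point. Let $r=\frac12\min(1,\Re\kappa,\Im\kappa)$. By the Riesz representation and Minkowski's inequality, the mean of $w_j^3$ over the disc of radius $r$ about $\kappa$ is at most $C(\la\kappa\ra/r)^C$. As $\log^+\|T_U\|$ is subharmonic, it obeys a bound of the same form at $\kappa$.

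On the imaginary axis $\log^+\|T_U\|=0$, so its extension by zero to the second quadrant is subharmonic. Lemma \ref{lev} now shows that, in the first quadrant and for $t\ge s$, $\log^+\|T_U(t,s)\|$ is bounded by the right side of \eqref{dich}. Comparison with harmonic measure in half-discs then gives
\begin{equation}\label{near}
\|T_U(\kappa;t,s)\|\le1+C\Re\kappa
\end{equation}
near each point of $i(0,\infty)$, uniformly in $t\ge s$.

Pass to a subsequence along which $t_{n+1}-t_n\to\infty$ and $\psi(\kappa,t_n)\to\psi^\infty(\kappa)$. By \eqref{jost}, $\psi^\infty\not\equiv0$. It is the value at $x=0$ of a bounded solution, and so is a multiple of the Jost vector of $u(0)$. Let $\Pi(\kappa)$ be a limit point of the normal family $T_U(\kappa;t_{n+1},t_n)$. Then
\[
\Pi\psi^\infty=\psi^\infty,\qquad\det\Pi=0,
\]
so $\Pi$ is a projection of rank one. For such a projection $\|\Pi-\Pi^*\|^2=\|\Pi\|^2-1$, and by \eqref{near} this tends to zero at the imaginary axis. By the reflection principle, the formula $\Pi(\kappa)=\Pi(-\bar\kappa)^*$ continues $\Pi$ to the upper half-plane.

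Put $\Pi(t)=T(t,0)\Pi\,T(0,t)$. In the first quadrant $T(t,s)\Pi(s)$ is a limit of $T_U(t_{n+1}+t,t_n+s)$, which proves \eqref{dich} there. In the second quadrant take adjoints and use \eqref{sym}. The lower half-plane is treated in the same way, with $t\le s$ and $T_U(t_n,t_{n+1})$.
\end{proof}

Taking adjugates in \eqref{dich} shows that the same bound holds for
\begin{equation}\label{dich2}
e^{-i\kappa^2(t-s)}T(t,s)(1-\Pi(s)).
\end{equation}
For a function with an asymptotic expansion $Y\sim\sum_{j\ge1}y_j\kappa^{-j}$ in $\Omega_R$, put
\[
[Y]_n=\sum_{j<n}|y_j|+\sup|\kappa|^n\Big|Y-\sum_{j<n}y_j\kappa^{-j}\Big| .
\]

\begin{proposition}\label{anal}
There are $R,c>0$ such that, for any limit solution, the functions $u(0,t)$, $p(t)$ and $m_\pm(\cdot,t)\in\cX(\Omega_R)$ are holomorphic and bounded in $|\Im t|<c$. There $[m_\pm]_n\le C_n$ for every $n$, and the traces of $m_\pm$ are $u,u'_\pm$.
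\end{proposition}

\begin{proof}
We first show that $|\kappa m|\le C$ in $\Omega_R$ for real $t$. Near the positive axis this is \eqref{jost}. If $|\Im\kappa^2|\ge c'|\kappa|^2$ and $|\kappa|$ is large, a contraction argument gives a solution $\tilde m=O(1/\kappa)$ of \eqref{ric} on $\RR$. Solutions of \eqref{lax} parallel to $(\tilde m,1)$ grow or decay at an exponential rate $O(1)$. Those parallel to $(1,-\tilde m^*(-\kappa))$ do so at the rate $-\Im\kappa^2+O(1)$. By \eqref{dich} and \eqref{dich2}, these two vectors span the range and the kernel of $\Pi$. Hence $\kappa(\Pi-\operatorname{diag}(0,1))$ is bounded for such $\kappa$. If $c'$ is small, \eqref{dich} and the Phragm\'en--Lindel\"of principle extend the bound across the imaginary axis.

Let $\mathbf m=(m_\pm,u,u_\pm')$, and let $G(\mathbf m)\in\cX^2$ denote the last two terms of \eqref{ric}. Take the Fourier transform of \eqref{ric} in $t$, and solve for $\mathbf m$ at large frequencies using (i) and (ii) of \S\ref{sect}, the latter for $\cA_{-q}$. With a cutoff $\chi\in C_c^\infty$ equal to $1$ near $0$, and $\Lambda$ large, we obtain
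\[
\mathbf m=\chi(D/\Lambda)\mathbf m+\mathcal K_\Lambda*G(\mathbf m),\qquad
\|\mathcal K_\Lambda(t)\|\le C|t|^{-1/2}\la\Lambda t\ra^{-2}.
\]
The kernel bound holds because, by \eqref{res} and Cauchy's estimates, the multiplier is a symbol of order $-1/2$. Since $\|G\|_\cX\le C(1+|p|)$, two applications of Young's inequality show that $\mathbf m$ is bounded.

The $L^1$ norm of $\mathcal K_\Lambda$ is $O(\Lambda^{-1/2})$. For $\Lambda$ large, this equation and its conjugate therefore determine $(\mathbf m,\bar{\mathbf m})$ by a polynomial contraction in a ball of $L^\infty$. The translates of $\chi(D/\Lambda)\mathbf m$ depend holomorphically on a complex shift, and so the same is true of $\mathbf m$ for small shifts. The expansion follows by iterating $m=u/\kappa+(u'+Dm-G)/\kappa^2$ and using Cauchy's estimates in $t$.
\end{proof}

\section{Estimates in real time}\label{real}

From now until the end of \S\ref{asy} we make the following assumption, which will lead to a contradiction:
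\begin{quote}
$(*)$ For a sequence $q\to0+$, $u=u_q$ is a limit solution of a solution satisfying \eqref{hyp}, and in \eqref{trap} we have $|X(0)|\ge\rho_0>0$.
\end{quote}
We pass to subsequences freely. In this section the symbols $O$ and $o$ are uniform in $t\in\RR$.

\subsection{Approximation by a free soliton}
The error in \eqref{trap} is as large as the velocity of the soliton. At $x=0$ the absence of radiation improves it.

\begin{lemma}\label{free}
For each $t$ there are numbers $(k^\circ,\ell^\circ)=e^{-i\theta}(\cosh X,-\sinh X)+O(h)$ such that $m_\pm^\circ=1/(\kappa k^\circ\pm\ell^\circ)$ satisfies
\[
1/m_\pm-1/m^\circ_\pm=o(h)\ \text{ locally uniformly in }\Sigma,\qquad [m_\pm-m_\pm^\circ]_n=o(h).
\]
The second estimate holds in $\Omega_{R'}$, for a fixed $R'$ and every $n$.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence of an arbitrary sequence of times. We may assume that $\theta=0$ at those times and that $X$ converges.

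Let $\sigma_3=\operatorname{diag}(1,-1)$, $\tilde\Pi(\kappa)=\sigma_3\Pi_-(-\kappa)\sigma_3$ and $\tilde T(\kappa)=\sigma_3T_-(-\kappa)\sigma_3$. These belong to the system \eqref{lax} with $u'=p+qu$, whose coefficients differ from those for $T_+$ by $O(q)$. Differentiate $T_+(t,s)\Pi_+(s)(1-\tilde\Pi(s))\tilde T(s,t)$ in $s$, and integrate from $s=t$ in the direction in which \eqref{dich2} gives decay. Do the same with $(1-\Pi_+)\tilde\Pi$. This gives $\Pi_+-\tilde\Pi=O(q/|\Im\kappa^2|)$, and so by Lemma \ref{lev}
\begin{equation}\label{match}
\Pi_+-\tilde\Pi=O(q)\quad\text{locally uniformly in }\CC\setminus\RR .
\end{equation}

The Jost vectors of $\sech(x-X)$ are $(\sech X,\kappa\mp\tanh X)/(\kappa+1)$. Put $g_\pm=1/m_\pm-\kappa\cosh X\pm\sinh X$. The Volterra equation and \eqref{trap} give
\begin{equation}\label{gb}
|g_\pm|\le Ch(\Re\kappa)^{-1/2}\quad\text{for bounded $\kappa$ with }\Re\kappa\ge Ch^2 .
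\end{equation}
By \eqref{dich} the $\Pi_\pm$ form normal families. The ranges of their limits are determined by \eqref{gb} and analytic continuation. Hence $g_\pm\to0$ locally uniformly in $\Sigma$, and \eqref{match} gives $g_+(\kappa)+g_-(-\kappa)=O(q)$ off the real axis. Consequently $|g_\pm/h|\le C|\Re\kappa|^{-1/2}$ locally in $\Sigma$, and $g_\pm/h$ is locally bounded by Lemma \ref{lev}. Along a subsequence, $g_\pm(\kappa)/h\to\pm g(\pm\kappa)$ with $g$ holomorphic in $\CC\setminus0$. By \eqref{gb} and Lemma \ref{lev}, $g=O(|\kappa|^{-1/2})$ at $0$. So $g$ is entire.

Next, for large $R$ we have $J=m_+(\kappa)+m_-(-\kappa)=O(q/\kappa^2)$ in $\Omega_R\cap(-\Omega_R)$. On the boundary rays this follows by subtracting the two equations \eqref{ric}, on the arcs from \eqref{match}, and inside from the Phragm\'en--Lindel\"of principle. Apply Cauchy's formula in $|\kappa|>R$ to the function equal to $\pm m_\pm(\pm\kappa)$ for $\pm\Re\kappa>0$. The integral of its jump $J$ is $O(q/\kappa)$, as one sees by tilting the contour. Therefore
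\[
m_\pm(\kappa)=\pm m^\sharp(\pm\kappa)+O(q/\kappa)\quad\text{in }\Omega_{2R},
\]
where $m^\sharp$, the integral over the circle, is holomorphic and vanishes at infinity. All the seminorms $[\cdot]_n$ of the error are bounded, so by interpolation they are $O(q^{3/4})=o(h)$.

Let $m^0=1/(\kappa\cosh X-\sinh X)$. Then $(m^\sharp-m^0)/h+g\,(m^0)^2\to0$ on $|\kappa|=2R$. By the maximum principle $(m^\sharp-m^0)/h$ converges uniformly outside that circle. Hence $g=O(\kappa)$ at infinity, so $g$ is affine. Define $k^\circ,\ell^\circ$ by $1/m_+^\circ=1/m^0+hg$.
\end{proof}

\subsection{The classical motion}
Let $P=\Im\int\bar u\,\partial_xu\,dx$, which is $O(h)$. Let $\tilde X=\frac12\int\chi|u|^2dx$, where now $\chi(x)$ is $x$ truncated at the levels $\pm2\log(1/q)$. By \eqref{trap} and Lemma \ref{free},
\begin{gather*}
\tilde X=X+O(h),\qquad \partial_t\tilde X=P+O(q),\\
\partial_tP=-4q\Re(\bar up)=-4q\frac{\sinh\tilde X}{\cosh^3\tilde X}+O(qh).
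\end{gather*}
Hence $4\sech^2\tilde X-P^2/q$ has derivative $O(q)$. Along a subsequence,
\begin{equation}\label{en}
4\sech^2X-P^2/q=E+o(1)\quad\text{for }|t|\le h^{-3/2},
\end{equation}
and $E<4$ by $(*)$. The functions $X(\tau/h)$ converge to a bounded solution of $\ddot X=-4\sinh X/\cosh^3X$. Boundedness forces $E>0$, and such a solution passes through $0$. So there is $t_*=O(1/h)$ with $X(t_*)=o(1)$.

\subsection{A change of variables}\label{toda}
Put $k=1/u$, $\ell=-p/u^2$ and $k_\pm'=qk\pm\ell$. Define
\begin{equation}\label{MN}
M_\pm=\frac{\kappa k+k'_\pm-1/m_\pm}{k^2},\qquad N_\pm=\frac{k^2}{\kappa k-k_\pm'-m_\pm^*}.
\end{equation}
The traces of $N_\pm$ are $k,k'_\pm$. We denote those of $M_\pm$ by $f_\pm,f_\pm'$. Without changing notation, we multiply $k,\ell,N_\pm$ by $e^{it}$ and $f_\pm,f'_\pm,M_\pm$ by $e^{-it}$. We also use the variable
\[
z=it,\qquad \partial=\partial_z=D,
\]
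so that real time is the imaginary $z$ axis. By Appendix \ref{alg}, for each sign,
\begin{align}
\partial N&=\nu N+\kappa k+k'+G=(1-\cA)N+G,\label{eN}\\
\partial M&=(\cA-1)M+2kfM-(\kappa k-k')M^2,\label{eM}
\end{align}
where from now on $G=-2kfN+(\kappa f-f')N^2$. The two sides are coupled by
\begin{equation}\label{jump}
f_+-f_-=-4q\frac{\ell}{k^2},\qquad f_+'+f_-'-q(f_++f_-)=-4q\frac{\ell^2}{k^3}.
\end{equation}
For a free soliton $M=0$ and \eqref{eN} is linear. To make \eqref{jump} homogeneous, put
\begin{gather*}
\phi_\pm=\frac{2q\ell^2}{(1+q)k^3}\mp\frac{2q\ell}{k^2},\qquad
\tilde M_\pm=M_\pm-\frac{\phi_\pm}{\kappa+1},\\
\Phi=\|\tilde M\|_\cM+|\phi_+|+|\phi_-| .
\end{gather*}
Then $|f_\pm|+|f_\pm'|\le C\Phi$, and
\begin{equation}\label{eMt}
\partial\tilde M=(\cA_q-1)\tilde M-\frac{\partial\phi}{\kappa+1}+2kfM-(\kappa k-k')M^2 .
\end{equation}
Here $\partial k$ and $\partial\ell$ are read off from the traces of the right side of \eqref{eN}. So \eqref{eN} and \eqref{eMt} form a semilinear parabolic system. Where $k\ne0$, its nonlinearity is holomorphic from $\cN^2\times\cM$ to $\cD^2\times\cX^2$. By the usual contraction argument, data at $z_0$ give a unique holomorphic solution in a sector
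\begin{equation}\label{sector}
|z-z_0|<r,\qquad|\arg(z-z_0)|<1/20,
\end{equation}
where $r$ depends only on bounds for the data and for $1/|k(z_0)|$.

Whenever $N_\pm$ has exactly one pole in $|\kappa-1|\le1/2$, and that pole is simple, we call it $\kappa_\pm$ and its residue $\alpha_\pm$. We then put
\begin{gather*}
\alpha_\pm=\tfrac12e^{b\mp a},\qquad V=\frac{\kappa_+-\kappa_-}h,\qquad
N_\pm^\circ=\frac{\alpha_\pm}{\kappa-\kappa_\pm}+\frac{\alpha_\mp}{\kappa+\kappa_\mp},\\
k_0=\alpha_++\alpha_-=e^b\cosh a,\qquad \ell_0=\kappa_+\alpha_+-\kappa_-\alpha_- .
\end{gather*}
The traces of $N^\circ_\pm$ are $k_0,\pm\ell_0$. Suppose that $k$ is bounded, that $\kappa_\pm$ is near $1$, and that $N_\pm$ is bounded on $|\kappa-1|=1/2$. Comparing polar parts in \eqref{eN} then gives
\begin{equation}\label{pole}
\partial\kappa_\pm=(\kappa_\pm f_\pm-f_\pm')\alpha_\pm,\qquad
\partial\alpha_\pm=(1-\kappa_\pm^2)\alpha_\pm+O(\Phi).
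\end{equation}

\begin{lemma}\label{base}
On the imaginary $z$ axis these quantities are defined, $\Phi=o(h)$, and $N_\pm=N^\circ_\pm+o(h)$ both in $\cN$ and locally uniformly in $\Sigma\setminus\{1\}$. Moreover
\[
\kappa_\pm=1+O(h),\quad a=X+O(h),\quad\Re b=O(h),\quad iV=P/h+o(1).
\]
\end{lemma}

\begin{proof}
Replace $m_\pm,k,k'_\pm$ in \eqref{MN} by $m_\pm^\circ,k^\circ,\pm\ell^\circ$. Then $M_\pm$ becomes $0$. The functions $N_\pm$ become rational of degree two and satisfy $N_-(\kappa)=-N_+(-\kappa)$. Up to a common phase, their coefficients are within $O(h)$ of those of $(\kappa\cosh X\mp\sinh X)/(\kappa^2-1)$. All claims but the last now follow from Lemma \ref{free} and Rouch\'e's theorem.

By \eqref{pole}, $\partial_ta=ihV+o(h)$ and $\partial_tV=o(1)$. Comparing the increments of $a$ and $\tilde X$ over a time interval of fixed length $t_1$ gives $|iV-P/h|\le C/t_1+o(1)$, and $t_1$ is arbitrary.
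\end{proof}

\section{Continuation to complex time}\label{cx}

\subsection{The bootstrap assumptions}
Define $\tau_*>0$ by $\sinh^2(\sqrt E\tau_*)=E/(4-E)$. The singularities of the classical orbit lie on $\Re z=\tau_*/h$. For $0\le\sigma\le(\tau_*+1)/h$, let $\triangle=\triangle_\sigma$ be the closed triangle with vertices $\pm ih^{-3/2}$ and $\sigma$. We call its side on the imaginary axis the base. The other two sides make an angle $O(h^{1/2})$ with the base. Put $d(z)=\max\{s\ge0:z+s\in\triangle\}$.

Choose $\eta=\eta(q)\to0$ with $\eta\ge h$, such that $\Phi\le\eta h$ on the base. We use the weights
\[
\bc=|\cosh a|,\qquad \bs=|\sinh a|+h,\qquad F=q\bc^{-3}+\eta he^{-\Re z/2}.
\]
Note that $\max(\bc,\bs)\ge1/2$.

Suppose that $(N_\pm,\tilde M)$ extends holomorphically to a neighbourhood of $\triangle_\sigma$, with values in $\cN^2\times\cM$ and with $k\neq0$. The equations of \S\ref{toda} persist by analytic continuation. The Riccati equation \eqref{eN} defines $N_\pm$ as a meromorphic function of $\kappa\in\Sigma$. We call $\sigma$ \emph{admissible} if, in addition, $\kappa_\pm$ and $\alpha_\pm$ are defined throughout $\triangle_\sigma$ and satisfy
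\begin{gather}
|k-k_0|\le\epsilon\bc,\qquad|\ell-\ell_0|\le\epsilon\bs,\qquad \bc^2\ge h/\epsilon,\label{A}\\
|\Re a|+|\Re b|\le K,\quad |\kappa_\pm-1|\le Kh/\bc,\quad hd\le K\bc^2,\quad \Phi\le\epsilon^{-1/2}F.\label{B}
\end{gather}
We fix $K$ large, then $\epsilon$ small, and then let $q\to0$. Constants $C,c$ may depend on $K$ but not on $\epsilon$, $q$ or $\sigma$. Constants $C_0,c_0$ do not depend on $K$ either.

In the next two subsections $\sigma$ is admissible. From \eqref{A} and \eqref{B},
\begin{equation}\label{crude}
|k|\asymp\bc,\quad|\ell|\le C\bs,\quad F\le C\epsilon h/\bc,\quad \Phi\le h/\bc\le\min(\bc,h^{1/2}).
\end{equation}
Since $\bc^2(z-s)\ge\max(h/\epsilon,hs/K)$, we also have
\begin{equation}\label{intPhi}
\int_0^{\Re z}\Phi(z-s)\,ds\le Ch^{1/2}.
\end{equation}

\subsection{Bounds for the Weyl functions}

\begin{lemma}\label{tame}
On $\triangle$, the functions $N_\pm$ are bounded locally uniformly in $\kappa\in\Sigma\setminus\{1\}$, and $\|N_\pm\|_\cN\le C$.
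\end{lemma}

\begin{proof}
Let $\kappa$ lie in a compact subset of $\Sigma\setminus\{1\}$, and suppose first that $|\Im\nu|\ge h^{1/10}$. For one of the two vertices $\pm ih^{-3/2}$, the unit vector $e$ pointing from that vertex to $z$ satisfies $\Re(\nu e)\le-|\Im\nu|/2$. Along the corresponding segment, \eqref{eN} gives
\[
\tfrac d{ds}|N|\le-\tfrac12|\Im\nu||N|+C+Ch^{1/2}|N|^2 .
\]
Hence $|N|\le C/|\Im\nu|$ throughout $\triangle$.

For general $\kappa$, write $N=y_1/y_2$ on the horizontal segment from the base to $z$, where
\[
\partial y_1=(\nu-kf)y_1+(\kappa k+k')y_2,\qquad \partial y_2=kfy_2-(\kappa f-f')y_1,
\]
and $y_2=1$ at the base. The functions $y_1$ and $h^{-2/5}(y_2-1)$ are holomorphic in $\kappa$. For $|\Im\nu|\ge h^{1/10}$ they are $O(1/|\Im\nu|)$, by the first step and \eqref{intPhi}. For $|\Im\nu|\le h^{1/10}$ they are bounded by $e^{C/h}\le\exp(C|\Im\nu|^{-10})$. By Lemma \ref{lev} they are locally bounded. This proves the first claim.

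On the boundary rays of $\Omega_2$ we have $\Re\nu\le-c|\kappa|^2$, and horizontal integration of \eqref{eN} gives $|\kappa N|\le C$. So $\|N\|_\cX\le C$ by the maximum principle. It follows that $\|G\|_\cD\le C\Phi\|N\|_\cD$. Duhamel's formula and \eqref{sgN} give
\begin{equation}\label{smooth}
\|N(z)\|_\cN\le C\|N(z-1)\|_\cX+C\sup_{[z-1,z]}\|G\|_\cD .
\end{equation}
For $\Re z\le1$ we start from the base instead, using Lemma \ref{base}. The last term is absorbed after taking the supremum over $\triangle$.
\end{proof}

We may now use \eqref{pole}. It shows that $\partial a$, $\partial b$, $\partial k_0$ and $\partial\ell_0$ are $O(h/\bc)$. Thus $\bs$ and $\bc^2$ are Lipschitz with constant $Ch$. As both are at least $h$, they are \emph{temperate}, in the sense that $W(z_1)\le C\la z_1-z_2\ra^CW(z_2)$. Together with \eqref{B}, the Lipschitz bound also gives
\begin{equation}\label{mono}
\bc^2(z-s)\ge c(\bc^2(z)+hs),\qquad 0\le s\le\Re z .
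\end{equation}

\begin{lemma}\label{side}
Let $W\ge h^5$ be temperate and let $s_0\ge0$. Let $Y(\kappa,z)$ be holomorphic for $z\in\triangle$ and for $\kappa$ in an open subset of $\CC\setminus0$. Suppose that $|Y|\le C$ and $|\partial Y-\nu Y|\le CW$ for $\Re z\ge s_0$, locally uniformly in $\kappa$. Then $|Y|\le CW$ for $\Re z\ge s_0+1$, locally uniformly in $\kappa$.
\end{lemma}

\begin{proof}
For $|\Im\nu|\ge h^{1/10}$, integrate along the slanted segment used above, starting where it meets $\Re z=s_0$. This part has length at least $ch^{-1/2}$, so the initial value is negligible and $|Y|\le CW|\Im\nu|^{-C}$. For $|\Im\nu|\le h^{1/10}$ the same bound follows from $|Y|\le C$. Apply Lemma \ref{lev}.
\end{proof}

Put $N^e=(N_++N_-)/2$ and $N^o=(N_+-N_-)/2$. They satisfy
\begin{equation}\label{eo}
(\partial-\nu)N^e=(\kappa+q)k+O(\Phi),\qquad(\partial-\nu)N^o=\ell+O(\Phi).
\end{equation}

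\begin{lemma}\label{weights}
\begin{enumerate}
\item[(a)] For $\Re z\ge1$ we have $N^e=O(\bc)$ and $N^o=O(\bs)$, locally uniformly in $\Sigma\setminus\{1\}$.
\item[(b)] If $\Re z$ stays bounded, then $N_\pm-N_\pm^\circ=o(h)$ in $\cN$. In particular $k-k_0$ and $\ell-\ell_0$ are then $o(h)$.
\item[(c)] On $\triangle$ we have $|\partial k|\le C\bc$ and $|\partial\ell|\le C\bs$.
\item[(d)] On $\triangle$ we have $\Phi\le CF$ and $\|\tilde M\|_\cM\le C\cE$, where
\[
\cE=(\epsilon+\mathbf 1_{d\le1})q\bc^{-3}+\eta he^{-\Re z/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{crude}, $\Phi\le C\min(\bc,\bs)$. So (a) follows from Lemma \ref{side}.

For bounded $\Re z$ we have $\bc\ge1/2$, and hence $\Phi=o(h)$. By \eqref{pole}, both $N$ and $N^\circ$ then solve $\partial N=(1-\cA)N$ up to $o(h)$ in $\cD$. Now (b) follows from Lemma \ref{base}.

Horizontal integration of \eqref{eo} on the rays of $\partial\Omega_2$, together with (a) and (b), gives $\|N^e\|_\cX\le C\bc$ and $\|N^o\|_\cX\le C\bs$. Applying \eqref{smooth} to $N^e$ and $N^o$ gives the same bounds in $\cN$. Since $\partial k$ is a trace of $\partial N^e$ and $\partial\ell$ is a trace of $\partial N^o$, this proves (c).

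By (c), $|\phi|+|\partial\phi|\le Cq\bc^{-3}$. Where $\Re z\ge1$ and $d\ge1$, Cauchy's estimates and \eqref{A} give $|\partial k|\le C\epsilon\bc$ and $|\partial\ell|\le C\epsilon$. There $|\partial\phi|\le C\epsilon q\bc^{-3}$. By \eqref{eMt} and \eqref{sgM},
\[
\|\tilde M(z)\|_\cM\le C\eta he^{-2\Re z/3}+C\int_0^{\Re z}s^{-3/4}e^{-2s/3}(|\partial\phi|+\Phi^2)(z-s)\,ds .
\]
Since $\Phi^2=o(F)$ and $q\le\eta h$, we obtain (d).
\end{proof}

\subsection{The classical motion in complex time}

\begin{lemma}\label{class}
The inequalities \eqref{B} are strict, $\sigma<(\tau_*+1)/h$, and $\bs\ge ch\Re z$. On any connected set where $\bc\le c_0$ we have, for one choice of sign,
\begin{equation}\label{lin}
|h^{-1}\partial\cosh^2a\mp4|\le1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $f_\pm=\phi_\pm+O(\cE)$ and $f'_\pm=-\phi_\pm+O(\cE)$. Also $k=e^b\cosh a\,(1+O(\epsilon))$ and $\ell=-e^b\sinh a+O(\epsilon)$. So \eqref{pole} becomes
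\begin{equation}\label{ode}
\begin{gathered}
\partial\kappa_\pm=\pm2q\frac{\sinh a}{\cosh^3a}+O(\cE),\qquad
\partial a=hV+O(\epsilon h/\bc),\\
\partial b=2-\kappa_+-\kappa_-+O(\epsilon h/\bc).
\end{gathered}
\end{equation}
By \eqref{mono} and \eqref{A}, the integrals over the horizontal segment from the base to $z$ satisfy
\[
\int\frac h\bc\le C,\qquad \int\frac h{\bc^4}\le\frac C{\bc^2(z)},\qquad
\int\cE\le\frac{C\epsilon h}{\bc(z)},\qquad\int\frac\cE\bc\le\frac{C\epsilon h}{\bc^2(z)} .
\]
Hence $|\kappa_++\kappa_--2|\le C_0h+C\epsilon h/\bc$. Using \eqref{en} and Lemma \ref{base} on the base, we also get $V^2+4\sech^2a=E+O(\epsilon/\bc^2)$. For $\xi=\sinh a$ this gives
\begin{equation}\label{xi}
(\partial\xi/h)^2=E(1+\xi^2)-4+O(\epsilon).
\end{equation}
Gronwall's inequality yields $|\xi|\le C_0$. It follows that $|\Re a|\le C_0$, $|\kappa_\pm-1|\le C_0h/\bc$ and $|\Re b|\le C_0$.

Let $\omega=\cosh^2a=1+\xi^2$. By \eqref{xi}, $(\partial\omega/h)^2=4(\omega-1)(E\omega-4)+O(\epsilon)$. This gives \eqref{lin} and $|\partial\omega|\le C_0h$. Suppose that $|\omega(z)|$ is small in terms of $C_0$ and $c_0$, and consider the disc of radius $|\omega(z)|/h$ about $z$. If it were contained in $\triangle$, then \eqref{lin} and Rouch\'e's theorem would produce a zero of $\omega$, contrary to \eqref{A}. It does not meet the base, where $|\omega|\ge1/2$. So it meets one of the other sides, and $hd\le2\bc^2$. If $|\omega(z)|$ is not small, then $hd\le\tau_*+1\le C_0\bc^2$. Together with Lemma \ref{weights}(d), this makes \eqref{B} strict for $K$ large and $\epsilon$ small.

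Finally, suppose that $\bc^2(z)\ge1/2K$. By \eqref{mono}, $\bc\ge c$ on the horizontal segment from the base to $z$. On that segment \eqref{ode} gives
\[
\partial\xi=hV\cosh a+O(\epsilon h),\qquad\partial(V\cosh a)=hE\xi+O(\epsilon h+\cE/h).
\]
With $\tau=h\Re z$, and with $X$ and $P$ evaluated at $t=\Im z$, we obtain
\begin{equation}\label{harm}
\xi(z)=\sinh X\cosh(\sqrt E\tau)-i\,\frac Ph\cosh X\,\frac{\sinh(\sqrt E\tau)}{\sqrt E}+O(\epsilon\tau+h).
\end{equation}
By \eqref{en}, the main term has modulus at least $(\sqrt{4-E}-o(1))\tau$. So $\bs\ge c\tau$ at such points. At all other points $\bs\ge1/2$.

If $\sigma=(\tau_*+1)/h$, take $z=it_*+\tau_*/h$. There $hd\ge1/2$, so $\bc^2\ge1/2K$. But \eqref{harm} gives $\xi=\pm i+O(\epsilon)$, that is, $\bc^2=O(\epsilon)$. This is impossible for small $\epsilon$.
\end{proof}

\subsection{The maximal triangle}

\begin{proposition}\label{max}
For small $q$ there is an admissible $\sigma$ such that one of the inequalities \eqref{A} is an equality at some point of $\triangle_\sigma$.
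\end{proposition}

\begin{proof}
Small $\sigma>0$ are admissible. This follows from Lemma \ref{base} and Proposition \ref{anal}, with \eqref{eN} and \eqref{eM} providing the continuation for bounded $\kappa$. Let $\sigma$ be the supremum of the admissible values.

On the smaller triangles the solution is uniformly bounded in $\cN^2\times\cM$, and $|k|$ is bounded below. Each point of $\triangle_\sigma$ off the base lies in a sector \eqref{sector} issuing from a point slightly to its left. By uniqueness, the solution extends to a neighbourhood of $\triangle_\sigma$. By Lemma \ref{tame}, no pole of $N_\pm$ reaches the circle $|\kappa-1|=1/2$. The poles are the zeros of one component of a nonvanishing holomorphic solution of a linear system, so their number inside the circle is unchanged. Hence $\sigma$ is admissible. If \eqref{A} were strict, Lemma \ref{class} would show that slightly larger values are admissible too.
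\end{proof}

\section{Asymptotic analysis in the triangle}\label{asy}

We keep the triangle given by Proposition \ref{max}, and show that \eqref{A} is in fact strict.

\subsection{The radiation generated by the impurity}\label{diff}
For $\kappa\in\CC\setminus\RR$ put $\mu_\pm=N_\pm/(\kappa+q)$ and
\[
\Delta(\kappa)=\mu_+(\kappa)-\mu_-(-\kappa),\qquad Z=\frac\kappa{8q}\big(\Delta(\kappa)-\Delta(-\kappa)\big).
\]
These functions are holomorphic across the imaginary $\kappa$ axis, where $\nu>1$. This is the form in which we use the absence of radiation. Write $\mu_+=Y_1+Y_2/\kappa$, with $Y_1$ and $Y_2$ even in $\kappa$. Let $\tilde F=q\bc^{-3}+\eta h$. This weight is temperate, and it satisfies $\Phi\le C\tilde F$, $\tilde F\le\bc$ and $\tilde F=o(\bs)$.

\begin{lemma}\label{Z}
For $\Re z\ge10$, locally uniformly in $\kappa\in\CC\setminus\RR$,
\begin{gather}
Y_1=\frac{N^e}{\kappa+q}+O(\tilde F),\qquad Y_2=N^o+O(\tilde F),\qquad Z=O(\bs^2\bc^{-3}),\notag\\
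(\partial-\nu)Z=\frac{2\ell Y_2}k+(\nu-1)\Big(\frac{2\ell Y_1Y_2}{k^2}-\frac{\ell^2Y_1^2}{k^3}\Big)+\frac{\ell^2Y_2^2}{k^3}+O\Big(\frac{\tilde F\bs}{\bc^{3}}\Big).\label{eZ}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eo} and Lemma \ref{side}, the parts of $N^e/(\kappa+q)$ and of $N^o$ which are odd in $\kappa$ are $O(\tilde F)$. This gives the first two formulas. In particular $Y_1=O(\bc)$ and $Y_2=O(\bs)$.

Put $e_\pm=f'_\pm-qf_\pm$. Appendix \ref{alg} gives
\begin{equation}\label{eD}
\begin{split}
(\partial-\nu)\Delta={}&-\frac{2q\ell}{\kappa^2-q^2}+\frac{8q\ell}k\mu_++O(\Phi|\Delta|)\\
&+q\Big(\frac{4\kappa\ell^2}{k^3}-\frac{4(\kappa^2-q^2)\ell}{k^2}-e_++e_-\Big)\mu_+^2 .
\end{split}
\end{equation}
The right side is $O(q\bs\bc^{-3}+h^{1/2}|\Delta|)$. Since $h^3\le q\bs$, six applications of Lemma \ref{side} give $\Delta=O(q\bs\bc^{-3})$. Taking the part of \eqref{eD} which is odd in $\kappa$ now gives \eqref{eZ}. The right side of \eqref{eZ} is $O(\bs^2\bc^{-3})$, and Lemma \ref{side} applied to $qZ$ gives the bound on $Z$.
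\end{proof}

We shall take limits around points $z_q\in\triangle$ with $\Re z_q\to\infty$. Every compact subset of $\{\Re z<0\}$ then lies in $\triangle-z_q$ for small $q$. For $y$ holomorphic and polynomially bounded in this half-plane, let $\spec(y)\subset[0,\infty)$ be the support of its Fourier transform on a vertical line, normalized so that $\spec(e^{\lambda z})=\{\lambda\}$.

\begin{lemma}\label{sp}
Let $Y(\nu,z)$ be holomorphic and polynomially bounded for $\Re z<0$ and $\nu$ near $\lambda_0\in\RR$. Suppose that $(\partial-\nu)Y=y+\sum_jc_j(\nu)y_j$, a finite sum with holomorphic $c_j$ and with $\lambda_0\notin\spec(y_j)$. Then $\lambda_0\notin\spec(y)$.
\end{lemma}

\begin{proof}
For $\lambda$ near $\lambda_0$ we have $(\lambda-\nu)\hat Y(\nu,\lambda)=\hat y(\lambda)$. Since $\hat Y$ is smooth in $\nu$ with values in distributions, we may restrict this identity to $\nu=\lambda$.
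\end{proof}

\subsection{Absence of threshold waves}

\begin{proposition}\label{outer}
If $\Re z_q\to\infty$ and $\bc^2(z_q)/h\to\infty$, then $k-k_0=o(\bc)$ and $\ell-\ell_0=o(\bs)$ at $z_q$.
\end{proposition}

\begin{proof}
By Lemma \ref{class}, $\bs(z_q)/h\to\infty$. Hence $h/\bc$ and $\tilde F$ are both $o(\min(\bc,\bs))$ at $z_q$, and $|\ell_0|\asymp\bs$ there. On bounded neighbourhoods of $z_q$ the functions $k_0,\ell_0,\bc,\bs$ are therefore constant up to factors $1+o(1)$.

Translate $z_q$ to $0$. Along a subsequence,
\[
\frac k{k_0(z_q)}\to\tilde k,\qquad\frac\ell{\ell_0(z_q)}\to\tilde\ell,\qquad
\frac{N^e}{\kappa k_0(z_q)}\to\tilde Y_1,\qquad\frac{N^o}{\ell_0(z_q)}\to\tilde Y_2 .
\]
The limits are bounded in $\Re z<0$, and the last two are holomorphic in $\kappa\in\Sigma\setminus\{1\}$. By Lemma \ref{weights}(c) it is enough to show that $\tilde k=\tilde\ell=1$.

From \eqref{eo} we get $(\partial-\nu)\tilde Y_1=\tilde k$ and $(\partial-\nu)\tilde Y_2=\tilde\ell$. Every real $\nu\ne0,1$ comes from some $\kappa\in\Sigma\setminus\{1\}$. By Lemma \ref{sp}, $\tilde k$ and $\tilde\ell$ have spectrum in $\{0,1\}$. Being bounded, they are linear combinations of $1$ and $e^z$. The residues of $N^e$ and of $\kappa N^o$ in $|\kappa-1|<1/2$ add up to $k_0/2$ and $\ell_0/2$, which determines the constant terms. Thus
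\[
\tilde k=1+r_1e^z,\quad\tilde\ell=1+r_2e^z,\quad
\tilde Y_1=-\frac{\tilde k-1/\nu}{\nu-1},\quad\tilde Y_2=-\frac{\tilde\ell-1/\nu}{\nu-1},
\]
and $|r_1|\le C\epsilon<1$ by \eqref{A}.

Let $A=\lim k_0(z_q)^2$ and $B=\lim\ell_0(z_q)^2$. Then $A-B=\lim e^{2b(z_q)}\ne0$. Multiply \eqref{eZ} by $(\nu-1)k_0(z_q)^3/\ell_0(z_q)^2$ and pass to the limit. For each $\nu>1$ we obtain a bounded solution of
\[
(\partial-\nu)\tilde Z=A\Big(-\frac{\tilde\ell^2}{\tilde k}+\frac1{\nu^2}\Big(\frac{2\tilde\ell}{\tilde k^2}-\frac{\tilde\ell^2}{\tilde k^3}\Big)\Big)+\frac B{\nu-1}\,\frac{\tilde\ell^2(\tilde\ell-1/\nu)^2}{\tilde k^3}.
\]
The right side is a power series in $e^z$. For an integer $\nu\ge2$, let $\Gamma_\nu$ be its coefficient of $e^{\nu z}$. Averaging against $e^{-\nu z}$ over a vertical line shows that $\Gamma_\nu=0$.

Suppose that $r_1\ne0$. Let $L=1-r_2/r_1$, which is the value of $\tilde\ell$ at the zeros of $\tilde k$. Partial fractions give, as $\nu\to\infty$,
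\[
(-r_1)^{-\nu}\Gamma_\nu=A\big(-\tfrac32L^2+O(1/\nu)\big)+B\big(\tfrac12\nu L^4+O(1)\big).
\]
As $(A,B)\ne(0,0)$, this forces $L=0$, that is, $\tilde\ell=\tilde k$. But then
\[
(-r_1)^{-\nu}\Gamma_\nu=\nu^{-2}\big(A+B/(\nu-1)\big),
\]
which cannot vanish for all $\nu$. Hence $r_1=0$.

Now $\Gamma_4=Br_2^4/3$, and if $B=0$ then $\Gamma_2=-5Ar_2^2/4$. Hence $r_2=0$ as well.
\end{proof}

\subsection{The singularity cannot be reached}

\begin{proposition}\label{inner}
We have $\min_\triangle\bc^2/h\to\infty$ as $q\to0$.
\end{proposition}

\begin{proof}
Suppose that $\bc^2(z_q)=O(h)$ along a subsequence. Then $\Re z_q\ge c/h$. Translate $z_q$ to $0$. By \eqref{lin} and \eqref{A}, along a further subsequence $h^{-1/2}k\to\tilde k$, where
\begin{equation}\label{root}
|\tilde k(z)|\asymp\la z\ra^{1/2},\qquad\Re z<0 .
\end{equation}
Also $\ell_0$ tends to a constant $\ell_*\ne0$. As in the previous proof, $\ell\to\ell_*(1+r_2e^z)$. Apply Proposition \ref{outer} at the points $z_q-1+2\pi ij_q$, where the integers $j_q$ tend to infinity sufficiently slowly. This is allowed by \eqref{root}, and it gives $r_2=0$. Therefore
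\[
\ell\to\ell_*,\qquad N_\pm\to\mp\ell_*/\nu,\qquad Y_1\to0,\qquad Y_2\to-\ell_*/\nu .
\]
By Lemma \ref{Z}, a subsequence of $h^{3/2}Z$ converges to a bounded solution of
\[
(\partial-\nu)\tilde Z=\ell_*^4\nu^{-2}\tilde k^{-3},
\]
holomorphic for $\nu$ near $(1,\infty)$. By Lemma \ref{sp}, $\spec(\tilde k^{-3})\subset[0,1]$.

Next, $h^{-1/2}\phi_\pm\to2\ell_*^2\tilde k^{-3}$. In Duhamel's formula for \eqref{eMt}, the initial term and the quadratic terms are $O(h)$. So the limits $\tilde f_\pm,\tilde f_\pm'$ of $h^{-1/2}f_\pm$ and $h^{-1/2}f'_\pm$ exist, and each has the form
\[
c_1\tilde k^{-3}(z)+\int_0^\infty\mathcal K(s)\,\partial(\tilde k^{-3})(z-s)\,ds,\qquad c_1\in\CC,\quad\mathcal K\in L^1 .
\]
Their spectra therefore lie in $[0,1]$. By \eqref{eN} and Lemma \ref{weights}(a), a subsequence of $h^{-1/2}N^e$ converges to a polynomially bounded solution of
\[
(\partial-\nu)\tilde N=\kappa\tilde k+\frac{\ell_*^2}{2\nu^2}\sum_\pm(\kappa\tilde f_\pm-\tilde f_\pm').
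\]
Lemma \ref{sp} now gives $\spec(\tilde k)\subset[0,1]$.

By the Paley--Wiener--Schwartz theorem, both $\tilde k$ and $\tilde k^{-3}$ extend to entire functions of exponential type. So $\tilde k$ has no zeros, and by Hadamard's theorem it is a constant multiple of $e^{\lambda z}$ for some $\lambda\in\CC$. This contradicts \eqref{root}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We have $\|v_{1+q}-\sech\|_{H^1}\to0$ as $q\to0$. Suppose that the theorem fails for some $\gamma$ and $\rho$. By \eqref{trap}, there are then $\rho_0>0$, a sequence $q\to0+$, and solutions $U_q$ satisfying \eqref{hyp} with $\limsup_{t\to\infty}|X(t)|>\rho_0$. For each $q$, take a limit solution along times at which $|X|\ge\rho_0$. These limit solutions satisfy $(*)$.

Proposition \ref{max} gives points $z_q$ at which one of the inequalities \eqref{A} is an equality. By Proposition \ref{inner}, for small $q$ it is not the third one. If $\Re z_q$ is bounded along a subsequence, the first two are excluded by Lemma \ref{weights}(b). If $\Re z_q\to\infty$, they are excluded by Propositions \ref{inner} and \ref{outer}. So $(*)$ is impossible, and the first statement is proved.

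The data in \eqref{double} have mass $2$ and energy $-\frac16-\frac q2(\sech^2a_0-v_0^2)$. Thus \eqref{hyp} holds with $\gamma=(\sech^2a_0-v_0^2)/2$, and \eqref{double} follows. \qed

\appendix
\section{The transformed equations}\label{alg}

We first work on one half-line, before the multiplication by $e^{\pm it}$. Write $v=\bar u$ and $v'=\bar u'$. By \eqref{ric}, $r=1/m$ solves
\[
Dr=-\kappa^2r+\frac{\kappa k-k'}{k^2}r^2-\frac{2v}kr+\kappa v-v' .
\]
Substituting $r=\kappa k+k'-k^2M$ gives
\begin{equation}\label{app}
DM=\kappa^2M-\kappa f-f'+2kfM-(\kappa k-k')M^2,
\end{equation}
where
\[
-k^2f=Dk+\frac{k'^2}k+v,\qquad -k^2f'=Dk'+\frac{k'^3}{k^2}+\frac{2vk'}k+v' .
\]
Letting $\kappa\to\infty$ in \eqref{app} shows that $f,f'$ are the traces of $M$. Inserting $k'_\pm=qk\pm\ell$ and $v_+'+v_-'=-2qv$ gives \eqref{jump}.

The same substitution takes the solution $-1/m^*(-\kappa)$ of \eqref{ric} to $-1/N(-\kappa)$, which therefore also solves \eqref{app}. This is equivalent to
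\[
-DN=\kappa^2N-\kappa k-k'+2kfN-(\kappa f-f')N^2 .
\]
Multiplying by $e^{\pm it}$ gives \eqref{eN} and \eqref{eM}.

Finally, in terms of $\mu_\pm=N_\pm/(\kappa+q)$ and $e_\pm=f_\pm'-qf_\pm$, equation \eqref{eN} reads
\[
(\partial-\nu)\mu_\pm=k\pm\frac\ell{\kappa+q}-2kf_\pm\mu_\pm+\big((\kappa^2-q^2)f_\pm-(\kappa+q)e_\pm\big)\mu_\pm^2 .
\]
Subtract the equation for $\mu_-(-\kappa)$ from that for $\mu_+(\kappa)$. On the right side, replace $\mu_-(-\kappa)$ by $\mu_+(\kappa)$, at the cost of an error $O(\Phi|\Delta|)$. By \eqref{jump}, the result is \eqref{eD}.

\end{document}
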